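\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[UKenglish]{babel}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{assumptions}{Standing assumptions}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\title{A Ding--Lee--Peres theorem for geodesic flows}
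\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a deterministic counterpart of the theorem of Ding, Lee and Peres on cover times, blanket times and the Gaussian free field. For the geodesic flow on a closed hyperbolic manifold, the expected time to visit every $\delta$-ball with at least $1-\epsilon$ times the correct frequency is at most $K\epsilon^{-2}$ times the expected time to visit each such ball once. Here $K$ depends only on the dimension and on a lower bound for the injectivity radius, so the comparison is uniform in the system as well as in the scale.

We find the order of both times in terms of the maximum of the Gaussian free field on the manifold, and the exact constant for the cover time when the field dominates. As applications we obtain a Dembo--Peres--Rosen--Zeitouni law for abelian covers, and show that on expander surfaces of genus $g$ most closed geodesics of length $Kg\log g$ are filling, as suggested by Dozier and Sapir.
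\end{abstract}

\section{Introduction}

Let $(\phi_t)$ be an ergodic flow on a compact metric space $Y$, with a fully supported invariant probability measure $\mu$. A typical orbit eventually enters every ball of radius $\delta$, and later still it has spent about the right amount of time in each. Following Jurga and Todd \cite{JT25,JT26}, we record these events by the \emph{cover time}
\[
\C_\delta(v):=\inf\{T>0:\ \{\phi_tv\}_{0\le t\le T}\text{ meets every ball of radius }\delta\}
\]
and, for $\epsilon\in(0,1)$, the \emph{$\epsilon$-approximate blanket time}
\[
\B^{1-\epsilon}_\delta(v):=\inf\Big\{T>0:\ \forall y\in Y,\ \int_0^T\one_{B(y,\delta)}(\phi_tv)\,dt\ge(1-\epsilon)T\mu(B(y,\delta))\Big\}.
\]
Always $\C_\delta\le\B_\delta^{1-\epsilon}$. This paper is about reversing the inequality in expectation, with a constant which does not depend on the system.

\subsection{Historical context and motivation}

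Winkler and Zuckerman \cite{WZ} conjectured that the blanket time of the random walk on a finite graph is at most $K_\epsilon$ times its cover time, with one constant for all graphs. Ding, Lee and Peres \cite{DLP} proved this with $K_\epsilon=O(\epsilon^{-2})$. They showed that both times have the order of the number of edges times the squared expected maximum of the Gaussian free field. The leading constant for the cover time was identified by Ding \cite{Ding} for trees and bounded degree graphs, and by Zhai \cite{Zhai} in general.

Dynamical cover times have been estimated for the chaos game \cite{JM,BJK}, for interval maps \cite{JT25} and for $\psi$-mixing systems \cite{Zhao}; see also the sharp results on maximal gaps in \cite{PY}. Dynamical blanket times were introduced in \cite{JT26}. There it is asked for which systems $\E_\mu\B_\delta^{1-\epsilon}\le K_\epsilon\E_\mu\C_\delta$ at all small scales, and this is proved, with $K_\epsilon=O(\epsilon^{-3})$, for absolutely continuous invariant measures of full-branch expanding interval maps.

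All of these results fix one system and let $\delta\to0$, so the global geometry of the system disappears into the constants. As is pointed out in \cite{JT26}, the force of the graph theorem is its uniformity over graphs, and it is unclear how much of this phenomenon survives in dynamics. We make that problem precise as follows.

\begin{ques}\label{q}
Is there a natural class of deterministic systems, as varied in its large-scale geometry as the class of bounded degree graphs, in which $K_\epsilon$ can be chosen independently of both the scale and the system? Is the cover time then governed by a Gaussian free field?
\end{ques}

We show that the answer to both parts is yes for geodesic flows on hyperbolic manifolds. We know of no earlier result relating the cover time of a deterministic system to the free field.

\textbf{Notation:} Unless stated otherwise, the positive constants $c,C,K$ and those implied by $O(\cdot)$ and $\asymp$ depend only on the parameters $d$ and $r_0$ below. They may change from line to line.

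\subsection{Our family of systems and results}

\begin{assumptions}
Fix $d\ge2$ and $r_0\in(0,1]$, and put $k=d-1$. Let $X$ be a closed connected oriented hyperbolic $d$-manifold with injectivity radius at least $r_0$ and volume $V$. Let $\phi_t$ be the geodesic flow on the unit tangent bundle $SX$ and $\mu$ the Liouville probability measure. Balls are taken either in $Y=SX$, with the Sasaki metric, or in $Y=X$, in which case only the base point of $\phi_tv$ is observed. We write $s=\dim Y-1$.
\end{assumptions}

Fix once and for all a smooth radial probability density $\psi$ on $\Hyp^d$, supported in a ball of radius $r_0/4$, and let $\psi_x$ be its copy centred at $x\in X$. Let $(\lambda_j,\varphi_j)_{j\ge1}$ be the non-zero eigenvalues and orthonormal eigenfunctions of $-\Delta$ on $X$, and let $\gamma_j$ be independent standard Gaussians. The \emph{Gaussian free field} at unit scale is
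\[
\eta_x:=\sum_{j\ge1}\gamma_j\lambda_j^{-1/2}\langle\psi_x,\varphi_j\rangle,\qquad x\in X.
\]
We set $R(x,x'):=\E(\eta_x-\eta_{x'})^2$ and
\[
M:=\E\max_{x\in X}\eta_x,\qquad R_*:=\max_{x,x'\in X}R(x,x'),\qquad P_\delta:=\delta^{-s}\log(V/\delta).
\]
The quantity $VP_\delta$ is the coupon collector's time for $\delta$-balls, while $M$ reflects the global geometry of $X$.

\begin{thm}\label{thm:main}
There is $\delta_0=\delta_0(d,r_0)>0$ such that for every $X$ satisfying the standing assumptions, every $\delta\le\delta_0$ and every $\epsilon\in(0,1)$,
\[
\E_\mu\C_\delta\asymp V(M^2+P_\delta)\qquad\text{and}\qquad
\E_\mu\C_\delta\le\E_\mu\B_\delta^{1-\epsilon}\le\frac{K}{\epsilon^2}\,\E_\mu\C_\delta .
\]
Moreover, for $T\ge K\epsilon^{-2}V(M^2+P_\delta)$,
\begin{equation}\label{eq:tail}
\mu\big(\B_\delta^{1-\epsilon}>T\big)\le C\exp\Big(-\frac{c\,\epsilon^2T}{V(R_*+\delta^{-s})}\Big).
\end{equation}
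\end{thm}

The dependence on $\epsilon$ is the same as in \cite{DLP}. When the field dominates we also obtain the leading constant.

\begin{thm}\label{thm:sharp}
If $\delta\le\delta_0$ and $P_\delta\le M^2$, then
\[
\E_\mu\C_\delta=\frac{d-1}{2}\,VM^2\bigg(1+O\bigg(\Big(\frac{R_*}{M^2}\Big)^{1/2}+\Big(\frac{P_\delta}{M^2}\Big)^{1/4}\bigg)\bigg).
\]
\end{thm}

The first corollary compares the dynamical and graph problems directly. Let $\mathcal G$ be the graph whose vertices form a maximal $r_0$-separated subset of $X$, two vertices being adjacent when their distance is at most $3r_0$. Let $t_{\rm cov}(\mathcal G)$ be the expected cover time of its simple random walk, maximised over starting vertices.

\begin{cor}\label{cor:graph}
For $\delta\le\delta_0$ we have $\E_\mu\C_\delta\asymp t_{\rm cov}(\mathcal G)+VP_\delta$.
\end{cor}

Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that the cover time of $(\Z/n\Z)^2$ is asymptotic to $\frac4\pi n^2\log^2n$. For a deterministic version, fix a manifold $X_0$ as above and a surjection $\pi_1(X_0)\to\Z^2$. Let $\alpha_1,\alpha_2$ be the harmonic $1$-forms representing its components, and put $A_{ij}=\int_{X_0}\langle\alpha_i,\alpha_j\rangle$.

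\begin{cor}\label{cor:torus}
Let $X_n$ be the corresponding cover of $X_0$ with deck group $(\Z/n\Z)^2$. For fixed $\delta\le\delta_0$, the cover time on $X_n$ satisfies
\[
\lim_{n\to\infty}\frac{\E_\mu\C_\delta}{n^2\log^2n}=\frac{(d-1)\vol(X_0)}{\pi\sqrt{\det A}}.
\]
\end{cor}

A closed geodesic on a surface is \emph{filling} if its complement is a union of discs. On surfaces of genus $g$ with spectral gap and systole bounded below, Dozier and Sapir \cite[Theorem 1.4]{DS} proved that most closed geodesics of length $Kg\log^2g$ are filling. They suggested \cite[Remark 1.5]{DS} that $Kg\log g$ might suffice and should be best possible. We prove that it suffices.

\begin{cor}\label{cor:fill}
Let $d=2$ and $\lambda>0$. There is $K=K(r_0,\lambda)$ such that if $X$ has genus $g$ and $\lambda_1\ge\lambda$, and $L\ge Kg\log g$, then the proportion of closed geodesics of length at most $L$ which are not filling is at most $e^{-L/(Kg)}$.
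\end{cor}

Our proofs use both constant curvature and the bound on the injectivity radius. We do not know whether the latter can be dropped.

\textit{Structure of the paper.} In \S\ref{outline} we outline the argument and state four key propositions. \S\ref{properties} sets up a Markov coding of the flow and the Green function estimates. The results above are deduced in \S\ref{mainproof}. Propositions \ref{prop:unit}--\ref{prop:miss} are proved in \S\ref{largedev}, and Proposition \ref{prop:compare} in \S\ref{networks}.

\section{Proof outline and key propositions}\label{outline}

\subsection{Relation to the graph setting}

On a graph, occupation times have sub-Gaussian increments in the square root of the effective resistance, and chaining bounds the blanket time from above \cite{KKLV,DLP}. The matching lower bound on the cover time rests on the Ray--Knight isomorphism theorem for reversible chains. Neither step is directly available here. The Markov chains which code a geodesic flow are far from reversible. Shadowing the geodesic by a Brownian path is not enough either, because the geodesic may cross a ball which the path avoids.

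We use instead the splitting of $\Delta$ into derivatives along the flow and along unstable horospheres, which underlies Ratner's mixing estimate \cite{Ratner} and Le Jan's central limit theorem \cite{LeJan}. We show that the horospherical part is an exact average of martingales, and this makes chaining possible. The same splitting shows that hitting times of unit balls are given by the Green function of $\Delta$, up to an error $O(V)$. Then, in the spirit of Matthews' method \cite{Matthews}, we pass from hitting times to cover times by a comparison with a finite network, to which Zhai's theorem applies.

\subsection{The dynamical setting}

Write $S_Tf(v):=\int_0^Tf(\phi_tv)\,dt$ and $m:=V\mu$. Throughout,
\[
\Lambda:=\log(V/\delta),\qquad\Lambda_0:=\log(2+V).
\]
As $V\ge c$, we may take $\delta_0$ so small that $\Lambda\ge\Lambda_0$ and $\Lambda\ge\frac12\log(1/\delta)$. In the propositions below, $T$ is a multiple of $\log 2$.

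A \emph{kernel} is a bounded, compactly supported, radial probability density $\kappa$ on $\Hyp^d$. Let $\kappa_x$ be the push-forward to $X$ of its copy centred at a lift of $x$, so that $\kappa_x(x')=\kappa_{x'}(x)$. We write $\kappa*h(x)=\langle\kappa_x,h\rangle$, an operation which commutes with $\Delta$. The \emph{local times} are $L^\kappa_x(T):=S_T\kappa_x$; their average over $x\in X$ is $T/V$. For $\kappa=\psi*\psi$ we write simply $L_x(T)$.

\subsubsection{Uniform large deviations for occupation times}

The first proposition treats the unit scale, and the second passes from there to scale $\delta$.

\begin{prop}\label{prop:unit}
If $\epsilon\in(0,1)$ and $t:=T/V\ge K\epsilon^{-2}M^2$, then
\[
\mu\Big(\max_x|L_x(T)-t|>\epsilon t\Big)\le Ce^{-c\epsilon^2t/R_*}.
\]
\end{prop}

\begin{prop}\label{prop:small}
Let $\kappa$ be a kernel, $\delta\le\delta_0$, $\epsilon\in(0,1)$ and $u>0$. Outside a set of measure $e^{-u}$, every $\delta$-ball $B\subset Y$ satisfies
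\[
(1-\epsilon)\inf_xL_x^\kappa(T)-\frac{C(u+\Lambda)}{\epsilon\delta^s}\le\frac{S_T\one_B}{m(B)}\le C\sup_xL_x^\kappa(T)+\frac{C(u+\Lambda)}{\delta^s}.
\]
Here $C$ may also depend on $\kappa$.
\end{prop}

\subsubsection{Estimates for the cover time}

There are two separate reasons why covering takes time. The first is local.

\begin{prop}\label{prop:miss}
There is $A_0=A_0(d,r_0)\ge1$ such that if $\rho$ is sufficiently small and $M^2\le P_\rho$, then $\mu(\C_{\rho/A_0}\ge VP_\rho)\ge\frac12$.
\end{prop}

The second is global. Let $\kappa^\circ$ be the normalised indicator of a ball whose radius, depending only on $d$, is fixed in \S\ref{networks}. Let $\mathcal T(\ell)$ be the least multiple $T$ of $\log2$ with $\inf_xL_x^{\kappa^\circ}(T)\ge\ell$.

\begin{prop}\label{prop:compare}
Let $\delta\le\delta_0$, $\beta\in(0,1]$ and $\ell\ge\Lambda_0$. Then
\begin{enumerate}[\rm(a)]
\item $\E_\mu\C_\delta\ge cVR_*-CV$;
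\item $\big(\frac{2}{kV}\E_\mu\C_\delta\big)^{1/2}\ge M-C\big(\beta M+\beta^{-1}\sqrt{\Lambda_0}+\sqrt{R_*}\big)$;
\item $\big(\frac{2}{kV}\E_\mu\mathcal T(\ell)\big)^{1/2}\le M+C\big(\beta M+\beta^{-1}\sqrt{\ell}+\sqrt{R_*}\big)$.
\end{enumerate}
\end{prop}

\section{Properties of our systems and measures}\label{properties}

\subsection{Frames and Markov coding}\label{coding}

Write $X=\Gamma\backslash\Hyp^d$ and $\mathsf G=\mathrm{SO}^\circ(d,1)$. Let $\Omega=\Gamma\backslash\mathsf G$ be the frame bundle, with projection $\pi:\Omega\to X$ and a metric coming from a fixed left-invariant metric on $\mathsf G$. Functions on $X$ and $SX$ are regarded as functions on $\Omega$, and $\mu$, $m$ also denote the Haar measures on $\Omega$ of mass $1$ and $V$.

The geodesic flow lifts to right multiplication by a subgroup $(a_t)$. The unstable horospherical subgroup $(n_\zeta)_{\zeta\in\R^k}$ satisfies $n_\zeta a_t=a_tn_{e^t\zeta}$. In suitable upper half-space coordinates, depending on $\omega\in\Omega$, the base point of $\omega n_\zeta a_t$ is $(\zeta,e^{-t})$, and there $\Delta=\partial_t^2+k\partial_t+e^{-2t}\Delta_\zeta$. So if $Z$ and $N_1,\dots,N_k$ are the vector fields generating $a_t$ and $n_\zeta$, then for smooth $U$ on $X$,
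\begin{equation}\label{eq:split}
\Delta U=Z(Z+k)U+\Delta^uU,\qquad\text{where }\Delta^u:=\sum_iN_i^2.
\end{equation}

Let $q\ge2$ be an integer, $\tau=\log q$ and $Q=[0,1)^k$. \emph{We take $q=2$ everywhere except in \S\ref{missing}.} Let $\omega$ have law $\mu$, let $\xi$ be an independent uniform point of $Q$, and put $v=\omega n_\xi$. By invariance of Haar measure, $v$ has law $\mu$ and is independent of $\xi$. Taking integer and fractional parts coordinatewise, define
\[
\F_j=\sigma(\omega,\lfloor q^j\xi\rfloor),\qquad\xi_j=\{q^j\xi\},\qquad v_j=va_{j\tau},\qquad\omega_j=v_jn_{-\xi_j}.
\]
Then $\omega_j=\omega n_{q^{-j}\lfloor q^j\xi\rfloor}a_{j\tau}$ is $\F_j$-measurable, while $\xi_j$ is uniform and independent of $\F_j$. The sequence $(\omega_j)$ is a Markov chain, and we call its transition operator $\mathsf P$. For bounded measurable $h$,
\begin{equation}\label{eq:P}
\mathsf P\text{ maps }\ \omega\mapsto\int_Qh(\omega n_\zeta)\,d\zeta\ \text{ to }\ \omega\mapsto\int_Qh(\omega n_\zeta a_\tau)\,d\zeta.
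\end{equation}
We call the orbit segment $v_ja_{[0,\tau]}$ the \emph{$j$th window}. Since $\xi$ is independent of $v$, any bounded measurable $F$ on $\Omega\times Q$ satisfies
\begin{equation}\label{eq:cond}
\E[F(\omega_j,\xi_j)\mid v]=\int_QF(v_jn_{-\zeta},\zeta)\,d\zeta .
\end{equation}

\subsection{The Green function}

Let $U_x$ be the mean zero solution of $-\Delta U_x=\psi_x-1/V$, and put $G(x,x'):=\psi*U_x(x')=\E\eta_x\eta_{x'}$. Then $\int_XU_x\,dx=0$, $\int_X\eta_x\,dx=0$ and
\begin{equation}\label{eq:var}
R(x,x')=\int_X|\nabla(U_x-U_{x'})|^2=\sup_h\frac{(\psi*h(x)-\psi*h(x'))^2}{\int_X|\nabla h|^2}.
\end{equation}

\begin{lma}\label{lem:green}
\begin{enumerate}[\rm(a)]
\item $|\nabla U_x|\le C$. Hence $U_x=G(x,\cdot)+O(1)$, the function $G$ is $C$-Lipschitz, and $R(x,x')\le C\dist(x,x')$.
\item $|G|\le R_*$ and $c\le R_*\le2\pi M^2$.
\item For $r\ge1$, $\E\max\{\eta_x-\eta_{x'}:R(x,x')\le r\}\le C\sqrt{r\Lambda_0}$. In particular $M^2\le CR_*\Lambda_0$.
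\end{enumerate}
\end{lma}

\begin{proof}
(a) Let $b=\max|\nabla U_x|$, attained at the centre of a ball $B$ of radius $r_0$. Let $s_1,s_2$ be the infimum and supremum of $U_x$ on $B$, so $s_2-s_1\le2b$. With $h=\min\{\max\{U_x,s_1\},s_2\}-s_1$,
\[
\int_B|\nabla U_x|^2\le\int_X\langle\nabla h,\nabla U_x\rangle=\int_Xh\,(\psi_x-1/V)\le2b.
\]
The interior gradient estimate gives $b\le C(\|\nabla U_x\|_{L^2(B)}+\|\Delta U_x\|_\infty)\le C(\sqrt b+1)$, so $b\le C$.

(b) As $\eta_x$ is the average over $x'$ of $\eta_x-\eta_{x'}$, we have $\E\eta_x^2\le R_*$. Taking $\dist(x,x')=r_0$ and $h=\psi_x$ in \eqref{eq:var} gives $R_*\ge c$. Finally $M\ge\E\max\{\eta_x,\eta_{x'}\}=\sqrt{R(x,x')/2\pi}$.

(c) By (a), $X$ is covered by $CV(1+t^{-2d})$ balls of radius $t$ for $\sqrt R$. Apply Dudley's entropy bound.
\end{proof}

The next lemma turns the Green function of $\Delta$ into a potential for the chain $(\omega_j)$. Put
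\[
z_x(\omega):=\int_Q\int_0^\tau\psi_x(\omega n_\zeta a_t)\,dt\,d\zeta.
\]

\begin{lma}\label{lem:potential}
For each $x\in X$ there is a function $u_x$ on $\Omega$ such that
\[
u_x-\mathsf Pu_x=z_x-\tau/V\qquad\text{and}\qquad u_x(\omega)=kG(x,\pi\omega)+O(1).
\]
\end{lma}

\begin{proof}
We have $\Delta^uU_x(\omega n_\zeta a_t)=e^{-t}\sum_i\partial_{\zeta_i}[N_iU_x(\omega n_\zeta a_t)]$. By Lemma \ref{lem:green}(a), the integral of this over $\zeta\in Q$ is $O(e^{-t})$. So
\[
u_x(\omega):=\int_Q(Z+k)U_x(\omega n_\zeta)\,d\zeta-\int_0^\infty\!\!\int_Q\Delta^uU_x(\omega n_\zeta a_t)\,d\zeta\,dt
\]
is well defined and equals $kG(x,\pi\omega)+O(1)$. By \eqref{eq:P} and \eqref{eq:split}, $\mathsf Pu_x(\omega)-u_x(\omega)=\int_Q\int_0^\tau\Delta U_x(\omega n_\zeta a_t)\,dt\,d\zeta=\tau/V-z_x(\omega)$.
\end{proof}

We also use the Sudakov--Fernique inequality: of two centred Gaussian processes, the one whose increments have larger variances has the larger expected maximum. For this and Dudley's bound see \cite[Chapters 7 and 8]{Ver}.

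\section{Proof of the main results}\label{mainproof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t=T/V\ge K\epsilon^{-2}(M^2+P_\delta)$; we may round $T$ down to a multiple of $\log2$. Apply Propositions \ref{prop:unit} and \ref{prop:small} with $\epsilon/3$ in place of $\epsilon$, with $\kappa=\psi*\psi$ and with $u=c\epsilon^2t\delta^s$. For small $c$ and large $K$, outside a set of the measure allowed in \eqref{eq:tail}, every $\delta$-ball satisfies
\[
S_T\one_B/m(B)\ge(1-\epsilon/3)^2t-\epsilon t/3\ge(1-\epsilon)t.
\]
This says that $\B_\delta^{1-\epsilon}\le T$, so \eqref{eq:tail} holds. Integrating it and using $R_*\le2\pi M^2$ gives $\E_\mu\B_\delta^{1-\epsilon}\le C\epsilon^{-2}V(M^2+P_\delta)$.

It remains to show that $\E_\mu\C_\delta\ge cV(M^2+P_\delta)$. Put $\rho=A_0\delta$, so that $P_\rho\asymp P_\delta$. If $M^2\le P_\rho$, Proposition \ref{prop:miss} gives the claim. Otherwise it is enough to prove $\E_\mu\C_\delta\ge cVM^2$, and we know that $M^2\ge\Lambda_0/(A_0\delta_0)$. Choose $\beta$, and then $\delta_0$, so small that the first two error terms in Proposition \ref{prop:compare}(b) total at most $M/4$. If the third is also at most $M/4$, we are done. If not, then $R_*\ge cM^2$, which is large when $\delta_0$ is small, and Proposition \ref{prop:compare}(a) applies.
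\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $\beta=(P_\delta/M^2)^{1/4}$, so that $\beta^{-1}\sqrt{P_\delta}=\beta M$. The lower bound is Proposition \ref{prop:compare}(b).

For the upper bound let $\ell=KP_\delta$. Apply Proposition \ref{prop:small} with $\kappa=\kappa^\circ$, $\epsilon=\frac12$ and $u=2\Lambda$. For $K$ large it gives $\mu(\mathcal T(\ell)\le j\tau<\C_\delta)\le(\delta/V)^2$ for each $j$. By \eqref{eq:tail}, the same event has measure at most $Ce^{-cj/(VM^2)}$. Summing the geometric mean of these two bounds over $j$,
\[
\E_\mu\C_\delta\le\tau\sum_{j\ge0}\mu(\C_\delta>j\tau)\le\E_\mu\mathcal T(\ell)+CM^2 .
\]
By Lemma \ref{lem:green}(c), $M^2\le CVM\sqrt{R_*}$. Now use Proposition \ref{prop:compare}(c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
We use the standard discretisation argument, compare \cite{Kanai}. The graph $\mathcal G$ is connected, has bounded degrees and has $\asymp V$ edges. By the Poincar\'e inequality on balls, the restriction of $\psi*h$ to $\mathcal G$ has energy at most $C\int|\nabla h|^2$. Conversely, a partition of unity extends any function on $\mathcal G$ to a function $h$ which is constant on the $r_0/4$-ball about each vertex, with $\int|\nabla h|^2$ at most $C$ times the original energy. By \eqref{eq:var}, $R$ is therefore comparable to the effective resistance of $\mathcal G$. Sudakov--Fernique and \cite{DLP} give $t_{\rm cov}(\mathcal G)\asymp V(\E\max_{x\in\mathcal G}\eta_x)^2$. By Lemma \ref{lem:green}(c) this maximum is $M+O(\sqrt{\Lambda_0})$, and $\Lambda_0\le P_\delta$.
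\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
Here constants may depend on $X_0$ and $\delta$. Fix $x\in X_n$. For $\theta\in(-\pi,\pi]^2\sm\{0\}$, let $\Delta_\theta$ be the Laplacian on $X_0$ twisted by the character $\theta$, and put $\hat g(\theta)=\langle\psi_x,(-\Delta_\theta)^{-1}\psi_x\rangle$. Decomposing into characters, for each deck transformation $z$,
\[
R(x,zx)=n^{-2}\sum_{\theta\ne0}2(1-\cos\theta\cdot z)\,\hat g(\theta),
\]
where $\theta$ runs over the characters of $(\Z/n\Z)^2$.

The lowest eigenvalue of $-\Delta_\theta$ vanishes only at $\theta=0$. Near $0$ it is simple and equals $\theta^TA\theta/\vol(X_0)+O(|\theta|^3)$, its eigenfunction depends analytically on $\theta$, and the other eigenvalues are bounded below \cite{PS}. Hence $\hat g(\theta)=(\theta^TA\theta)^{-1}+O(|\theta|^{-1})$.

Let $|z|\ge1$ be the length of a shortest representative of $z\neq 0$. The error in $\hat g$ and the terms with $|\theta|<1/|z|$ contribute $O(1)$ to the sum. So do the remaining cosine terms, by summation by parts. Comparing what is left with an integral,
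\[
R(x,zx)=\frac{\log|z|}{\pi\sqrt{\det A}}+O(1).
\]
The effective resistance of the graph $(\Z/n\Z)^2$ satisfies the same formula with $\det A=1$. By \cite{DPRZ} and \eqref{eq:zhai} below, the free field on that graph has expected maximum $M_n\sim\sqrt{2/\pi}\log n$. In Sudakov--Fernique, additive errors $O(1)$ in the variances can be absorbed by adding independent Gaussians, at a cost $O(\sqrt{\log n})$. With Lemma \ref{lem:green}(c) this gives $M=(\det A)^{-1/4}M_n+O(\sqrt{\log n})$. Since $R_*$ and $P_\delta$ are $O(\log n)$, Theorem \ref{thm:sharp} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fill}]
Here $Y=SX$, $V=4\pi(g-1)$, and constants may depend on $\lambda$. We have $R_*\le4\|\psi\|_2^2/\lambda$, so $M^2\le C\log g$. Fix a small $\delta=\delta(r_0)$. By \eqref{eq:tail}, $\mu(\C_\delta\ge T)\le Ce^{-cT/g}$ for $T\ge Cg\log g$.

For each oriented closed geodesic $\gamma$ with length in $(T-\delta,T]$, choose a tangent vector $v_\gamma$. Let $B_\gamma$ be the set of $v$ whose orbit stays within $\delta$ of that of $v_\gamma$ during $[0,T]$. Then $\mu(B_\gamma)\ge ce^{-T}/g$. These sets are disjoint, because uniformly close loops are freely homotopic.

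If $\gamma$ is not filling, there is a simple closed geodesic which it does not cross transversally. So $\gamma$ avoids the $2\delta$-ball about a unit normal to that geodesic, and $\C_\delta\ge T$ on $B_\gamma$. Thus at most $Cge^T\mu(\C_\delta\ge T)$ geodesics in this range of lengths are not filling. Summing over ranges, at most $Cg(e^{L/2}+e^{L-cL/g})$ closed geodesics of length at most $L$ are not filling.

The effective prime geodesic theorem \cite[\S3]{DS} shows that there are at least $ce^L/L$ closed geodesics of length at most $L$, once $L\ge C\log g$. The result follows for $K$ large.
\end{proof}

\section{Martingales and occupation times}\label{largedev}

For $F$ on $\Omega\times Q$, let $F_l(\omega,\zeta)$ be the average of $F(\omega,\cdot)$ over the dyadic cube of side $2^{-l}$ containing $\zeta$. Then $F_l(\omega_j,\xi_j)=\E[F(\omega_j,\xi_j)\mid\F_{j+l}]$. If $F$ is uniformly Lipschitz in $\zeta$ then $F_l\to F$ uniformly. We write $T=J\tau$, and fix a smooth $\chi\ge0$ supported in $[\frac14,\frac34]^k$ with integral $1$.

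\begin{lma}\label{lem:hoeffding}
For $0\le j<J$ and $l\ge0$, let $D_{j,l}$ be $\F_{j+l+1}$-measurable with $\E[D_{j,l}\mid\F_{j+l}]=0$. Suppose that $|D_{j,l}|\le s_{j,l}$, where $s_{j,l}$ is $\F_{j+l}$-measurable. If $\alpha_l>0$ and $\sum_l\alpha_l\le1$, then, provided the series converges,
\[
\E\exp\sum_{j,l}\big(D_{j,l}-s_{j,l}^2/\alpha_l\big)\le1.
\]
\end{lma}

\begin{proof}
By Fatou's lemma we may assume that only finitely many terms are non-zero. The sum of the $D_{j,l}$ with $j+l=i$ is a martingale difference. Its square is at most $\sum_{j+l=i}s_{j,l}^2/\alpha_l$ by Cauchy--Schwarz. Apply Hoeffding's lemma successively in $i$.
\end{proof}

\subsection{The unit scale}

\begin{lma}\label{lem:div}
For smooth $U$ on $X$, let $e_U(x)=\int_{B(x,C)}|\nabla U|^2$. For all $\theta\in\R$,
\[
\E_\mu\exp\big(\theta S_T\Delta^u(\psi*U)-C\theta^2S_Te_U\big)\le1.
\]
\end{lma}

\begin{proof}
Put $W=\psi*U$ and
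\[
h_i(\omega)=\int_0^\tau e^{-t}N_iW(\omega a_t)\,dt,\qquad F(\omega,\zeta)=\sum_i\partial_{\zeta_i}\big[\chi(\zeta)h_i(\omega n_\zeta)\big].
\]
Then $F_0=0$. Since $\int\partial_i\chi=0$, equation \eqref{eq:cond} gives
\begin{equation}\label{eq:exact}
\E[F(\omega_j,\xi_j)\mid v]=\sum_iN_ih_i(v_j)=\int_0^\tau\Delta^uW(v_ja_t)\,dt.
\end{equation}
By the Poincar\'e inequality, the derivatives of $W$ of orders $1$ to $3$ at $x$ are at most $C\|\nabla U\|_{L^2(B(x,r_0))}$. So $F(\omega,\cdot)$ has Lipschitz constant at most $Ce'(\omega)^{1/2}$, where $e'(\omega)$ is the energy of $U$ in a ball of fixed radius about $\pi\omega$.

Apply Lemma \ref{lem:hoeffding} with $D_{j,l}=\theta(F_{l+1}-F_l)(\omega_j,\xi_j)$, $s_{j,l}=C|\theta|2^{-l}e'(\omega_j)^{1/2}$ and $\alpha_l=2^{-l-1}$. If the radius in the definition of $e_U$ is large enough, then $e_U\ge e'(\omega_j)$ throughout the $j$th window. Hence
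\[
\E\exp\Big(\theta\sum_{j<J}F(\omega_j,\xi_j)-C\theta^2S_Te_U(v)\Big)\le1.
\]
Now condition on $v$, and use Jensen's inequality and \eqref{eq:exact}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unit}]
Put $H_x=S_T\Delta^u(\psi*U_x)$. By \eqref{eq:split} and Lemma \ref{lem:green},
\begin{equation}\label{eq:LH}
L_x(T)-t=-S_T\Delta(\psi*U_x)=-H_x+O(R_*).
\end{equation}
Let $E_\lambda$ be the event that $\max_xL_x(T)\le\lambda$. On $E_\lambda$ the orbit spends time at most $C\lambda$ in any ball of radius $C$. So by Fubini's theorem and \eqref{eq:var}, $S_Te_U\le C\lambda R(x,x')$ on $E_\lambda$, where $U=U_x-U_{x'}$. By Lemma \ref{lem:div}, the continuous process $\one_{E_\lambda}H_x$ has sub-Gaussian increments for the metric $C\sqrt{\lambda R}$.

Generic chaining and Talagrand's majorising measure theorem \cite[Theorems 8.5.5 and 8.6.1]{Ver} now give, for all $u>0$,
\[
\mu\Big(E_\lambda\cap\Big\{\max_{x,x'}|H_x-H_{x'}|>C\sqrt\lambda\,(M+u\sqrt{R_*})\Big\}\Big)\le2e^{-u^2}.
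\]
As $\int_XH_x\,dx=0$, the maximum here dominates $\max_x|H_x|$.

Suppose that $\max_x|L_x(T)-t|>\epsilon t$. Let $\lambda$ be the least number of the form $2^it$, $i\ge1$, for which $E_\lambda$ holds. Then $\max_x|L_x(T)-t|>\epsilon\lambda/4$. For $K$ large, \eqref{eq:LH} and the last display with $u^2=c\epsilon^2\lambda/R_*$ show that this has probability at most $2\exp(-c2^i\epsilon^2t/R_*)$. Sum over $i$.
\end{proof}

\subsection{Small scales}

For $f$ on $\Omega$ and $g\in\mathsf G$ put $f^g(\omega)=f(\omega g)$. We show that $f$ and its translates have almost the same occupation times. Unstable translations are handled by a forward martingale and stable ones by a backward martingale, in the manner of Lyons and Zheng \cite{LZ}.

\begin{lma}\label{lem:transport}
Let $\mathsf K\subset\mathsf G$ be compact, $\delta\le1$ and $i\ge1$. Let $f:\Omega\to[0,1]$ be $2^i\delta^{-1}$-Lipschitz, with support lying over a $\delta$-ball of $X$. For all $g,g'\in\mathsf K$ and $\epsilon\in(0,1)$,
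\[
\E_\mu\exp\Big(\frac{c\,\epsilon}{\delta i^2}\big[(1-\epsilon)S_Tf^g-S_Tf^{g'}\big]\Big)\le1,
\]
where $c$ may depend on $\mathsf K$.
\end{lma}

\begin{proof}
\emph{Unstable translations.} For $|w|\le\frac18$ put
\[
F^w(\omega,\zeta)=\int_0^\tau\chi(\zeta+e^{-t}w)\,f(\omega n_\zeta a_tn_wg)\,dt.
\]
Since $n_\zeta a_tn_w=n_{\zeta+e^{-t}w}a_t$, the mean $F_0^w(\omega)$ does not depend on $w$. By \eqref{eq:cond},
\begin{equation}\label{eq:Fw}
\E\Big[\sum_{j<J}F^w(\omega_j,\xi_j)\,\Big|\,v\Big]=S_Tf^{n_wg}(v).
\end{equation}

Write $F=F^w$. The group $\{n_\zeta a_t\}$ acts simply transitively on $\Hyp^d$. So, after lifting, the map sending $(\zeta,t)\in Q\times[0,\tau]$ to the base point of $\omega n_\zeta a_tn_wg$ is uniformly bi-Lipschitz. Its image meets at most $C$ lifts of the given $\delta$-ball. Thus the integrand vanishes outside $C$ Euclidean balls of radius $C\delta$ in the variables $(\zeta,t)$. It follows that $0\le F\le C\delta$, that $\int_QF\,d\zeta\le C\delta^{k+1}$, and that $F$ is $C2^i$-Lipschitz in $\zeta$. Therefore
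\[
|F_{l+1}-F_l|\le b_l:=C\delta\min\{(2^l\delta)^k,\,1,\,2^{i-l}/\delta\},\qquad b:=\Big(\sum_l\sqrt{b_l}\Big)^2\asymp\delta i^2.
\]
Since $F\ge0$, we also have $|F_{l+1}-F_l|\le2^kF_l$.

Let $\theta=\pm2^{-k-2}\epsilon/b$ and put
\[
\alpha_l=\sqrt{b_l/b},\qquad\beta_l=\epsilon|\theta|\alpha_l,\qquad\theta_l=\theta+\sum_{l'>l}\beta_{l'}.
\]
Then $\sum\alpha_l=1$ and $|\theta_l|\le2|\theta|$. Apply Lemma \ref{lem:hoeffding} with $D_{j,l}=\theta_l(F_{l+1}-F_l)$ and $s_{j,l}^2=2^{k+2}\theta^2b_lF_l$, evaluated at $(\omega_j,\xi_j)$. We have $s_{j,l}^2/\alpha_l=\beta_lF_l$, and summation by parts gives
\[
\sum_l\big[\theta_l(F_{l+1}-F_l)-\beta_lF_l\big]=\theta(F-F_0)-\epsilon|\theta|F_0.
\]
Write $\Sigma^w=\sum_{j<J}F^w(\omega_j,\xi_j)$ and $\Sigma=\sum_{j<J}F_0(\omega_j)$. Taking the two signs in turn, with $\theta$ now the positive value,
\[
\E e^{\theta[\Sigma^0-(1+\epsilon)\Sigma]}\le1,\qquad\E e^{\theta[(1-\epsilon)\Sigma-\Sigma^w]}\le1.
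\]
By Jensen's inequality the first exponent may be multiplied by $\frac{1-\epsilon}{1+\epsilon}\ge1-2\epsilon$. Cauchy--Schwarz then eliminates $\Sigma$ and gives $\E\exp(\frac\theta2[(1-2\epsilon)\Sigma^0-\Sigma^w])\le1$. Conditioning on $v$ and using \eqref{eq:Fw} proves the lemma for $g'=n_wg$.

\emph{Stable translations.} Choose $\iota\in\mathsf G$ with $\iota a_t\iota^{-1}=a_{-t}$, and put $\bar n_w=\iota n_w\iota^{-1}$. The map $v\mapsto v'=va_T\iota$ preserves $\mu$, and $S_Tf^g(v)=S_Tf^{\iota^{-1}g}(v')$. So the case $g'=\bar n_wg$ follows from the previous one.

\emph{General translations.} The elements $n_w,\bar n_w$ with $|w|\le\frac18$ form a compact symmetric generating set of $\mathsf G$. By Baire's theorem there is $p=p(\mathsf K)$ such that $g$ can be joined to $g'$ by a chain $g=g_0,\dots,g_p=g'$ of left multiplications by such elements. The chain stays in a fixed compact set. With $S^{(r)}=S_Tf^{g_r}$ and $\rho=1-\epsilon/p$,
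\[
(1-\epsilon)S^{(0)}-S^{(p)}\le\rho^pS^{(0)}-S^{(p)}=\sum_{r<p}\rho^{p-1-r}\big(\rho S^{(r)}-S^{(r+1)}\big).
\]
H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Give $g$ the probability density on $\mathsf G$ obtained by lifting $\kappa$. The average of $f^g(\omega)$ over $g$ is $\int f(\omega')\kappa_{\pi\omega'}(\pi\omega)\,dm(\omega')$. Hence the average of $S_Tf^g$ lies between $m(f)L_-$ and $m(f)L_+$, where $L_-$ and $L_+$ are the infimum and supremum of $L_x^\kappa(T)$. In Lemma \ref{lem:transport}, take one of $g,g'$ to be the identity and average over the other using Jensen's inequality. By Markov's inequality, each of
\begin{equation}\label{eq:single}
S_Tf\ge(1-\epsilon)m(f)L_--\frac{C\delta i^2u}{\epsilon},\qquad S_Tf\le2m(f)L_++C\delta i^2u
\end{equation}
fails with probability at most $e^{-u}$.

All $\delta$-balls in $Y$ have the same measure $m_\delta\asymp\delta^{s+1}$. The upper bound in the proposition follows from \eqref{eq:single} at scale $3\delta$, by a union bound over the points of a $\delta$-net. We use functions equal to $1$ on the $2\delta$-ball, and supported in the $3\delta$-ball, about these points.

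For the lower bound we may assume that $\epsilon\le\frac18$. For $i\ge0$ fix a $2^{-i-4}\delta$-net of $Y$ with at most $e^{C(\Lambda+i)}$ points. Given $y$, let $y_i$ be a nearest point of this net. Let $f_i$ be the function of the distance to $y_i$ which equals $1$ up to distance $(1-2^{-i-1})\delta$, and then falls linearly to $0$ over a further distance $2^{-i-4}\delta$. With $f_{-1}=0$,
\[
f_{i-1}\le f_i\le\one_{B(y,\delta)},\qquad m(f_i)\ge(1-C2^{-i})m_\delta .
\]
So $h_i=f_i-f_{i-1}$ takes values in $[0,1]$, is $C2^i\delta^{-1}$-Lipschitz, and has $m(h_i)\le C2^{-i}m_\delta$. As $y$ varies there are at most $e^{C(\Lambda+i)}$ possibilities for $h_i$.

Let $I=\lceil\log_2(1/\epsilon)\rceil$. For $i\le I$, apply \eqref{eq:single} to every possible $h_i$, with $\epsilon2^{i/2}$ in place of $\epsilon$ and $u+C(\Lambda+i)$ in place of $u$. Outside a set of measure $e^{-u}/2$ we obtain, for all $y$,
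\begin{align*}
S_T\one_{B(y,\delta)}&\ge\sum_{i\le I}\Big[(1-\epsilon2^{i/2})m(h_i)L_--\frac{C\delta(i+1)^2(u+\Lambda+i)}{\epsilon2^{i/2}}\Big]\\
&\ge(1-C\epsilon)m_\delta L_--\frac{C\delta(u+\Lambda)}{\epsilon}.
\end{align*}
Replace $\epsilon$ by $\epsilon/C$.
\end{proof}

\subsection{Missing a small ball}\label{missing}

\begin{proof}[Proof of Proposition \ref{prop:miss}]
In this proof $\Lambda=\log(V/\rho)$. Let $T$ be a multiple of $\log 2$ close to $KVP_\rho$, with $K$ large. By Propositions \ref{prop:unit} and \ref{prop:small}, with probability at least $\frac34$ the orbit spends time at most $K_1\rho\Lambda$ in every $2\rho$-ball up to time $T$. Call this event $E$.

We now use the coding of \S\ref{coding} with a large $q$, and put $J=\lfloor T/\tau\rfloor$. A window which meets $B(y,\rho)$ spends time at least $\rho$ in $B(y,2\rho)$. So on $E$, at most $K_1\Lambda$ of the first $J$ windows meet any given $\rho$-ball. The constant $K_1$ does not depend on $q$, and neither will the constants $C$ below.

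As $\zeta$ varies in a cube of side $q^{-l}$, the segments $\omega n_\zeta a_{[0,\tau]}$ stay within $C_0q^{1-l}$ of each other in $Y$. Let $l$ be least such that $C_0q^{1-l}\le\rho/2$. Put $A_0=2C_0q^3$ and $\delta=\rho/A_0$, so that $\delta\le q^{-l-1}$. Let $\mathcal Y$ be a maximal $\rho$-separated subset of $Y$; it has $n\ge cV\rho^{-s-1}\geq cV\rho^{-2}$ points.

For $y\in\mathcal Y$, let $E_{y,j}\in\F_{j+l+1}$ be the event that $\omega_jn_\zeta a_{[0,\tau]}$ meets $B(y,\delta)$ for some $\zeta$ in the $q$-adic cube of side $q^{-l-1}$ containing $\xi_j$. Put $p_{y,j}=\Prob(E_{y,j}\mid\F_{j+l})$. We record two facts.
\begin{enumerate}[(i)]
\item $p_{y,j}\le Cq^{-k}\log q$. Indeed, the segments issuing from a cube of side $q^{-l}$ meet at most $C\tau$ lifts of the $\delta$-ball in $X$ under $B(y,\delta)$. In upper half-space coordinates each lift confines $\zeta$ to a ball of radius $C\delta$, which meets at most $C$ of the $q^k$ subcubes.
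\item If $p_{y,j}>0$, then the $j$th window meets $B(y,\rho)$. In particular, for each $j$ this happens for at most $C\tau/\rho$ points $y$.
\end{enumerate}

Call $j$ \emph{active} for $y$ if it is one of the first $\lfloor K_1\Lambda\rfloor$ indices with $p_{y,j}>0$. This is an $\F_{j+l}$-measurable property. Hence
\[
W_y(J'):=\prod_{\substack{j<J'\\ j\text{ active for }y}}\frac{1-\one_{E_{y,j}}}{1-p_{y,j}}
\]
is a martingale for $(\F_{J'+l})_{J'\geq 0}$ with mean $1$. By (i) we can fix $q=q(d,r_0)$ so large that $0\le W_y\le H:=(V/\rho)^{1/4}$.

Let $\nu_j$ be the number of $y$ for which $j$ is active, and $W=\sum_yW_y(J)$. By (ii), $\nu_j\le C\tau/\rho$, and also $\sum_j\nu_j\le nK_1\Lambda$. By orthogonality of martingale increments,
\[
\frac{\Var W}{(\E W)^2}\le\frac{H^2}{n^2}\,\E\sum_{j<J}\nu_j^2\le\frac{C\tau K_1H^2\Lambda}{n\rho}\le C\tau K_1\Lambda\Big(\frac\rho V\Big)^{1/2}.
\]
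This is at most $\frac14$ when $\rho$ is small. So $E\cap\{W>0\}$ has probability at least $\frac12$.

On $E$, every $j<J$ with $p_{y,j}>0$ is active for $y$. So on $E\cap\{W>0\}$ there is $y$ for which no $E_{y,j}$ with $j<J$ occurs. The orbit then misses $B(y,\delta)$ up to time $J\tau\ge VP_\rho$.
\end{proof}

\section{Comparison with electrical networks}\label{networks}

Consider a connected network on a finite set $\A$, with conductances $c_{ab}$. Put $c_a=\sum_bc_{ab}$ and $\mathbf c=\sum_ac_a$. Let $\mathcal R$ be its effective resistance and $\mathcal R_*=\max\mathcal R$. Let $\mathcal M$ be the expected maximum of its free field, the centred Gaussian process whose increments have variances $\mathcal R$. For the random walk on the network, write $T_A$ for the time needed to visit all of $A\subset\A$. Zhai's theorem \cite[Theorem 1.1]{Zhai}, which is proved there for networks, gives on taking expectations
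\begin{equation}\label{eq:zhai}
\E_aT_\A=\frac{\mathbf c}2\Big(\mathcal M^2+O\big(\mathcal M\sqrt{\mathcal R_*}+\mathcal R_*\big)\Big)\qquad(a\in\A),
\end{equation}
with a universal constant.

\subsection{From hitting times to cover times}

In the next lemma $\sigma_a$ should be thought of as the time at which some other process hits the target $a$, and $h_a$ as a potential for that target.

\begin{lma}\label{lem:compare}
On a filtered probability space, suppose that for each $a\in\A$ we are given a stopping time $\sigma_a$ and an adapted process $h_a$ with $|h_a|\le b_*$, such that $h_a(j\wedge\sigma_a)+j\wedge\sigma_a$ is a martingale. Put $\sigma=\max_a\sigma_a$. If
\begin{equation}\label{eq:hyp}
h_b(\sigma_a)-h_a(\sigma_a)\ge\tfrac12\mathcal R(a,b)\qquad\text{whenever }a\ne b\text{ and }\sigma_a\le\sigma_b,
\end{equation}
then $\sqrt{2\E\sigma}\ge\mathcal M-C\sqrt{\mathcal R_*+b_*}$. If instead \eqref{eq:hyp} holds with $\le$ in place of $\ge$, then $\sqrt{2\E\sigma}\le\mathcal M+C\sqrt{\mathcal R_*+b_*}$.
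\end{lma}

\begin{proof}
Put $F(a,A)=\E_aT_A/\mathbf c$ and $H(a,b)=F(a,\{b\})$. The commute time identity and the cycle identity for reversible chains \cite[Chapter 10]{LP} give
\[
H(a,b)=\tfrac12\mathcal R(a,b)+\varphi(b)-\varphi(a),\qquad\varphi(b):=\frac1{2\mathbf c}\sum_ac_aH(a,b)\in[0,\mathcal R_*].
\]
Replacing $h_a$ by $h_a+\varphi(a)$, we may put $H(a,b)$ on the right of \eqref{eq:hyp}, and then $|h_a|\le b_*+\mathcal R_*$.

Let $p$ be the transition operator of the walk and $T_b^+$ the first return time to $b$. For $b\in A$ define
\[
w^A_b:=\frac{c_b}{\mathbf c}\,\E_b\big(T_b^+-T_{A\sm\{b\}}\big)_+ ,
\]
with $T_\emptyset=0$. These weights are non-negative and decrease as $A$ grows. For non-empty $A$, conditioning on the first step gives
\[
(1-p)F(\cdot,A)=\frac1{\mathbf c}-\sum_{b\in A}\frac{w_b^A}{c_b}\one_b.
\]
Summing against $(c_a)$ shows that $\sum_{b\in A}w_b^A=1$. Comparing with the case where $A$ is a single point, and using that harmonic functions are constant, we find $\gamma(A)\in\R$ such that
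\begin{equation}\label{eq:rep}
F(\cdot,A)=\sum_{b\in A}w_b^AH(\cdot,b)+\gamma(A),\qquad\gamma(\{b\})=0.
\end{equation}

Now put $\Phi(j,A)=\sum_{b\in A}w_b^Ah_b(j)+\gamma(A)$. Let $a\in A$ and suppose that $A'=A\sm\{a\}$ is non-empty. We have $F(a,A)=F(a,A')$ and $\sum_{b\in A'}(w_b^{A'}-w_b^A)=w_a^A$. So \eqref{eq:rep} gives
\begin{equation}\label{eq:jump}
\Phi(j,A')-\Phi(j,A)=\sum_{b\in A'}\big(w_b^{A'}-w_b^A\big)\big(h_b(j)-h_a(j)-H(a,b)\big).
\end{equation}

List $\A$ as $a_1,\dots,a_n$ in increasing order of $\sigma_a$, breaking ties by a fixed rule. Put $A_r=\{a_r,\dots,a_n\}$, $t_r=\sigma_{a_r}$ and $t_0=0$. The set $A_r$ is known at time $t_{r-1}$, and $\Phi(j,A_r)+j$ is a martingale between $t_{r-1}$ and $t_r$. Each $\sigma_a$ has finite mean because $h_a$ is bounded. So optional stopping gives
\[
\E\sigma=\E\big[\Phi(0,\A)-\Phi(\sigma,A_n)\big]+\sum_{r<n}\E\big[\Phi(t_r,A_{r+1})-\Phi(t_r,A_r)\big].
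\]
By \eqref{eq:rep}, the first term is $F(a,\A)+O(b_*+\mathcal R_*)$ for any $a$. By \eqref{eq:jump}, the remaining terms are all non-negative under the first hypothesis and all non-positive under the second. Apply \eqref{eq:zhai}.
\end{proof}

\subsection{Networks from the manifold}

The function $R$ need not be the resistance of a network, but it is close to one.

\begin{lma}\label{lem:network}
Let $\A\subset X$ be $1$-separated and $\beta\in(0,1]$. There is a network on $\A$ whose resistance $R_\beta$ satisfies, for $x\ne x'$,
\[
\frac{R(x,x')}{1+C\beta}+\frac2\beta\le R_\beta(x,x')\le R(x,x')+\frac2\beta .
\]
\end{lma}

\begin{proof}
For $\varphi\in\R^\A$ put
\[
\mathcal Q(\varphi)=\inf_h\Big[\int_X|\nabla h|^2+\beta\sum_{x\in\A}\int_X\psi_x\,(h-\varphi(x))^2\Big].
\]
This quadratic form vanishes exactly on constants, and does not increase when $\varphi$ is composed with a $1$-Lipschitz function. So it is the energy form of a connected network \cite[\S2.1]{Kigami}, and $R_\beta(x,x')=\sup_\varphi(\varphi(x)-\varphi(x'))^2/\mathcal Q(\varphi)$.

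By the Poincar\'e inequality, the variances of $h$ under the densities $\psi_x$, $x\in\A$, total at most $C\int|\nabla h|^2$. So the bracket lies between the values at $\lambda=1$ and $\lambda=1+C\beta$ of
\[
\lambda\int_X|\nabla h|^2+\beta\sum_{x\in\A}(\psi*h(x)-\varphi(x))^2.
\]
For this last form the supremum is $R(x,x')/\lambda+2/\beta$, by \eqref{eq:var} and Cauchy--Schwarz.
\end{proof}

\subsection{Proof of the comparison result}

Choose $r_1=r_1(d)$ so that $\dist(\pi(\omega n_\zeta a_t),\pi\omega)\le r_1-1$ for $\zeta\in Q$ and $t\in[0,\tau]$. The kernel $\kappa^\circ$ is the normalised indicator of a ball of radius $2r_1+1$.

\begin{proof}[Proof of Proposition \ref{prop:compare}]
With $u_x$ from Lemma \ref{lem:potential}, put
\[
h_x(j)=\frac V\tau\Big(\frac k2G(x,x)-u_x(\omega_j)\Big).
\]
Then $|h_x|\le CVR_*$ and
\begin{equation}\label{eq:drift}
\E[h_x(j+1)\mid\F_j]=h_x(j)-1+\frac V\tau z_x(\omega_j).
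\end{equation}
If $\dist(\pi\omega_j,x)\le C$, then $u_{x'}(\omega_j)=kG(x,x')+O(1)$ for every $x'$. Since $G$ is symmetric, in this case
\begin{equation}\label{eq:diff}
h_{x'}(j)-h_x(j)=\frac{kV}{2\tau}\big(R(x,x')+O(1)\big).
\end{equation}

(a) Let $\sigma_x$ be the first $j$ with $\dist(\pi\omega_j,x)\le r_1$. For $j<\sigma_x$ we have $z_x(\omega_j)=0$, and the $j$th window stays at distance more than $1$ from $x$. So $h_x(j)+j$ is a martingale up to time $\sigma_x$, and $\C_\delta\ge\tau\sigma_x$. Since $G(x,\cdot)$ has mean zero, optional stopping gives
\[
\tau\E\sigma_x=V\,\E[u_x(\omega_{\sigma_x})-u_x(\omega_0)]=V(kG(x,x)+O(1)).
\]
This proves (a), because $R_*\le4\max_xG(x,x)$.

(b) We may assume that $\beta$ is small. Let $\A\subset X$ be maximal subject to $R(x,x')\ge\beta^{-2}$ for distinct points. By Lemma \ref{lem:green}, $\A$ is $1$-separated and
\[
\E\max_{x\in\A}\eta_x\ge M-C\beta^{-1}\sqrt{\Lambda_0}.
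\]
If $\A$ is a single point, this already proves (b). Otherwise Lemma \ref{lem:network} gives $R_\beta=(1+O(\beta))R$ on $\A$. By \eqref{eq:diff}, the times $\sigma_x$ then satisfy \eqref{eq:hyp} for the network with resistance $\mathcal R=\frac{kV}\tau(1-C\beta)R_\beta$. By Sudakov--Fernique, this network has
\[
\mathcal M\ge\sqrt{kV/\tau}\,\big(M-C\beta M-C\beta^{-1}\sqrt{\Lambda_0}\big),
\]
and $\mathcal R_*\le CVR_*$. As $\C_\delta\ge\tau\max_{x\in\A}\sigma_x$, Lemma \ref{lem:compare} gives (b).

(c) We convert the accumulation of local time into a covering problem. Let $\mathcal N$ be a maximal $1$-separated subset of $X$, and let $\sigma'$ be the first $j$ such that $\sum_{j'<j}z_x(\omega_{j'})\ge C_1\ell$ for all $x\in\mathcal N$. If $z_x(\omega_j)>0$, the whole $j$th window lies within $2r_1$ of $x$. Every point of $X$ is within distance $1$ of $\mathcal N$, and $z_x\le C$. So for $C_1$ large, $\mathcal T(\ell)\le\tau\sigma'$.

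Fix a constant $z_*$ with $z_x\le z_*/2$ for all $x$, and put $n=\lceil\exp((2C_1/z_*+1)\ell)\rceil$. Place $n$ clocks at each $x\in\mathcal N$, and let $\A$ be the set of clocks. Conditionally on the chain, each clock at $x$ rings at time $j+1$ with probability $z_x(\omega_j)/z_*$, independently of all other rings. We add the rings to the filtration. Let $\sigma_a$ be the first ring of the clock $a$, and $\sigma=\max_a\sigma_a$.

If $\sigma'>j$, then at some $x$ each clock is still silent at time $j$ with conditional probability at least $e^{-2C_1\ell/z_*}$. So $\sigma>j$ with conditional probability at least $1-\exp(-e^\ell)\ge1-(2+V)^{-1}$. Hence
\begin{equation}\label{eq:clocks}
\E_\mu\mathcal T(\ell)\le(1+1/V)\,\tau\E\sigma .
\end{equation}

For a clock $a$ at $x$, put $h_a(j)=h_x(j)-\frac V\tau z_*\one_{\{\sigma_a=j\}}$. By \eqref{eq:drift}, $h_a(j)+j$ is a martingale up to time $\sigma_a$. At that time $\pi\omega_j$ is within $C$ of $x$. So by \eqref{eq:diff}, for a clock $b$ at $x'$,
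\[
h_b(\sigma_a)-h_a(\sigma_a)\le\frac{kV}{2\tau}\big(R(x,x')+C_2\big).
\]

Take the network on $\mathcal N$ with resistance $(1+C\beta)R_\beta$, where $C$ is the constant of Lemma \ref{lem:network}. Attach each clock to its site by an edge of resistance $C_2$. Reduce this network to the vertex set $\A$, which preserves effective resistances, and multiply all resistances by $kV/\tau$. For distinct clocks,
\[
\mathcal R(a,b)=\frac{kV}\tau\big((1+C\beta)R_\beta(x,x')+2C_2\big)\ge\frac{kV}\tau\big(R(x,x')+C_2\big).
\]
So the second case of Lemma \ref{lem:compare} applies, with $\mathcal R_*+b_*\le CV(R_*+\beta^{-1})$.

To bound $\mathcal M$, compare by Sudakov--Fernique with $\sqrt{1+C\beta}\,(\eta_x+\beta^{-1/2}\gamma_x)+\sqrt{C_2}\,\gamma_a$, where the $\gamma_x$ and $\gamma_a$ are independent standard Gaussians. Since $\log\#\A\le C\ell$,
\[
\mathcal M\le\sqrt{kV/\tau}\,\big(M+C\beta M+C\sqrt{\ell/\beta}\big).
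\]
Lemma \ref{lem:compare} and \eqref{eq:clocks} now give (c). The factor $1+1/V$ is absorbed because $M/V\le C\sqrt{R_*}$ by Lemma \ref{lem:green}(c).
\end{proof}

\end{document}
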